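\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\IC}{\mathbf{IC}}
\newcommand{\IH}{I\!H}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\git}{/\!\!/}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
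\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\Large\bf The intersection cohomology rings of quiver varieties\\[3pt]
and symplectic moduli spaces}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We show that the intersection cohomology sheaf is a commutative ring object in the derived category for every affine quiver variety, for moduli spaces of Higgs bundles and character varieties of curves, and for moduli spaces of sheaves on K3 and abelian surfaces with generic polarization. No symplectic resolution is assumed. The product is constructed on equivariant stalks from a commuting family of wall-crossing operators. It is then glued by a parity argument, carried out on all spaces with the same local structure at once.
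\end{quote}}

Intersection cohomology restores Poincar\'e duality on a singular variety, but it gives up the cup product. Braden and Proudfoot \cite{BP} found that affine unimodular hypertoric varieties are an exception: their IC sheaves are commutative ring objects in the equivariant derived category. They asked whether other symplectic varieties behave in the same way, pointing to quiver varieties and moduli spaces of Higgs bundles. For quiver varieties this is part of a conjecture of Proudfoot \cite[3.4.4]{Pr}. McBreen and Proudfoot \cite{MP} later recovered the hypertoric ring by specializing quantum cohomology at $q=1$, and conjectured that this works for the global intersection cohomology of any cone with a conical symplectic resolution. Products on global intersection cohomology are also known for affine Schubert varieties \cite{Ha} and Baily--Borel compactifications \cite{Ni}.

In this paper we answer the question for the standard families of singular symplectic moduli spaces. We prove that the IC sheaf is a commutative ring object for every affine quiver variety, for Higgs moduli spaces and character varieties, and for moduli spaces of sheaves on K3 and abelian surfaces with generic polarization (Theorem \ref{main}). Their intersection cohomology therefore has a cup product, which in the compact case refines the intersection pairing (Corollary \ref{cup}). Apart from the quiver varieties these spaces are not cones, and the singular ones rarely have a symplectic resolution (see \cite{KLS}), so they lie outside the scope of \cite{MP}.

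The proof has a local part and a global part. In the local part, Sections \ref{s1} to \ref{s4}, we add flags to a quiver variety $X$. This produces a smooth variety whose walls are all elementary flops, and whose cohomology contains $\IH^\bullet(X)$ inside a sign-isotypic component. The device comes from \cite{CB4,HLV}, and has recently been applied to BPS cohomology in \cite{DH}. The flops define commuting operators depending on a parameter $\chi$. They are modeled on quantum multiplication by divisors \cite{BMO,MO}, and letting $\chi$ tend to zero is our version of the idea of \cite{MP}, but we use no Gromov--Witten theory. We show that $\IH^\bullet(X)$ splits off as a joint generalized eigenspace and that the resulting product has no poles in codimension one. It can therefore be evaluated at $\chi=0$.

In the global part, Section \ref{s5}, we glue these local rings. The gluing in \cite{BP} requires strata with no odd cohomology, which we do not have. We replace $X$ by the category of all spaces with the same local models. Its strata are classifying spaces of reductive groups, and there the parity argument applies.

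We do not prove the presentation of the ring that is also predicted in \cite[3.4.4]{Pr}. Our product is independent of the choices made in its construction, but we do not claim that it is the only one.

\section{Quiver varieties, flags, and walls}\label{s1}
We begin by stating the main theorem. We then introduce the smooth varieties used to prove it and describe how they change across a wall.

\subsection{The main theorem}
All sheaves and cohomology groups have rational coefficients, and $\IC_X$ is normalized to be $\Q$ in degree zero on the smooth locus. A {\bf ring structure} on $\IC_X$ is a commutative and associative morphism $\IC_X\otimes\IC_X\to\IC_X$ for which the natural map $\Q_X\to\IC_X$ is a unit.

Let $Q$ be a quiver, with loops allowed, and let $V=\bigoplus V_i$ have dimension vector $d$. We discard vertices with $d_i=0$. Put $G=\prod GL(V_i)$, and let $E$ be the space of representations of the doubled quiver on $V$, with moment map $\mu_E\colon E\to\fg^*$. The {\bf affine quiver variety} $X(Q,d)=\mu_E^{-1}(0)\git G$ parametrizes semisimple modules over the preprojective algebra. Nakajima's framed varieties $\mathfrak M_0$ are special cases \cite[\S1]{CB1}. Let $\Gamma$ be any connected reductive group of linear substitutions of the doubled arrows that rescale the preprojective relation.

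\begin{theorem}\label{main}
Let $X$ be one of the following varieties.
\begin{itemize}
\item[(a)] The affine quiver variety $X(Q,d)$, for any $Q$ and $d$.
\item[(b)] The moduli space of semistable Higgs bundles of any rank and degree on a smooth projective curve of genus at least two, or the $GL_r$ character variety of such a curve.
\item[(c)] The moduli space of semistable sheaves on a projective K3 or abelian surface with a Mukai vector $\mathbf v$ of positive square. We assume that the polarization is generic, in the sense that all Jordan--H\"older factors have Mukai vectors proportional to $\mathbf v$.
\end{itemize}
Then $\IC_X$ has a ring structure. In case (a) it has one in the $\Gamma$-equivariant derived category.
\end{theorem}

\begin{corollary}\label{cup}
For these varieties $\IH^\bullet(X)$ is a graded commutative ring, and the maps $H^\bullet(X)\to\IH^\bullet(X)\to H^\bullet(X^{\rm reg})$ are ring homomorphisms. In case (c) it is a Poincar\'e duality algebra, and $(a,b)\mapsto\int ab$ is the Goresky--MacPherson intersection pairing.
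\end{corollary}

\begin{proof}
Only the last statement needs comment. Since $\IC_X$ is self-dual, a morphism $\IC_X\otimes\IC_X\to\omega_X[-2\dim X]$ is determined by its restriction to $X^{\rm reg}$, where the two pairings agree.
\end{proof}

\begin{remark}
If $d=(1,\dots,1)$ then $X(Q,d)$ is a unimodular hypertoric variety. The uniqueness statement in \cite{BP} shows that our torus-equivariant ring is then the one constructed there.
\end{remark}

\subsection{Models}
Let $a_{ij}$ be the number of arrows from $i$ to $j$ in the doubled quiver, and put
\[(d',d'')=2\sum d'_id''_i-\sum a_{ij}d'_id''_j.\]
We call $d$ {\bf good} if $(d',d'')\le-2$ whenever $d=d'+d''$ is a sum of two nonzero dimension vectors. By \cite[Theorems 1.2 and 5.6]{CB1} this holds if and only if there is a simple module of dimension $d$. In that case $\mu_E^{-1}(0)$ is reduced and irreducible, and its general point is simple.

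A {\bf marking} is a finite list of nonzero representations $F_j=\bigoplus_iV_i\otimes U_{ij}$ of $G$ such that $\sum_j\dim U_{ij}\ge3$ for every $i$. It is {\bf full} if for every $i$ some $F_j$ is a multiple of $V_i$. Put $H=\prod GL(F_j)\supset G$, and identify $\fh$ with $\fh^*$. Let $\mathsf S\subset\fh$ be the Slodowy slice of an $\mathfrak{sl}_2$-triple that commutes with $G$. The {\bf model} attached to these data is the smooth affine Hamiltonian $H$-variety
\begin{equation}\label{model}
Z=H\times_G\{(e,\nu)\in E\times\mathsf S\mid\mu_E(e)=\nu|_{\fg}\},\qquad\mu[h,e,\nu]=h\nu h^{-1}.
\end{equation}
It is {\bf ordinary} if the triple is zero, so that $\mathsf S=\fh$. In that case $X:=\mu^{-1}(0)\git H$ equals $X(Q,d)$. The summand $E^G$ contributes only a trivial factor to $Z$, and the {\bf reduced} model is obtained by removing it.

Scaling on $E$ and the Kazhdan action on $\mathsf S$ give a $\C^*$-action that contracts $Z\git H$ to a point. Throughout, $T$ is a torus that contains this $\C^*$, acts on $Z$ commuting with $H$, and rescales $\mu$ by a character $\hbar$. For an ordinary model we require that a finite cover of $T$ act through the arrows and the spaces $U_{ij}$. For other models we take $T=\C^*$.

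\begin{lemma}\label{slice}
Near a closed orbit on which $\mu$ is nilpotent, an ordinary model is analytically isomorphic, compatibly with $H$ and $\mu$, to the product of a reduced model and a vector space near its base point. If $\mu$ vanishes on the orbit, the new model is ordinary. Its vertices are then the distinct simple summands of the corresponding module, and its form $(\,,)$ is pulled back from that of $Q$. In particular it is good if $d$ is.
\end{lemma}

\begin{proof}
Losev's slice theorem \cite{Lo} gives an isomorphism of saturated neighborhoods with \eqref{model}, formed from the stabilizer, the Slodowy slice at the value of $\mu$, and the symplectic slice representation. A pair $(e,\nu)$ with closed orbit is a semisimple representation of a quiver. Its stabilizer is thus the product of the general linear groups of its multiplicity spaces. The slice representation is a subquotient of a sum of $\Hom$ spaces between them, so up to trivial summands it comes from a doubled quiver. For the local quiver when $\mu=0$, see \cite[\S4]{CB3}.
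\end{proof}

\subsection{Flags}
Let $n=\sum\dim F_j$, and divide $\{1,\dots,n\}$ into blocks of sizes $\dim F_j$. The Weyl group $W$ of $H$ acts on $\fa=\{u\in\Q^n\mid\sum u_a=0\}$. A {\bf root} is a form $\rho(u)=u_a-u_b$ with $a\ne b$ in one block. We also regard it as a vector in $\fa$, and write $s_\rho$ for its reflection. Let $N$ be the number of positive roots and $\Delta$ their product.

A subset $A\subset\{1,\dots,n\}$ is {\bf admissible} if there is a dimension vector $0<d'<d$ such that $A$ has $\sum_id'_i\dim U_{ij}$ elements in the $j$th block for all $j$. We put $\alpha_A(u)=\sum_{a\in A}u_a$. A {\bf wall} is a root or a form $\alpha_A$ with $A$ admissible, taken up to sign. The next lemma plays the part of the unimodularity hypothesis in \cite{BP}.

\begin{lemma}\label{triples}
Distinct walls are not proportional. If three distinct walls are linearly dependent, they can be signed so that their sum is zero.
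\end{lemma}

\begin{proof}
This is clear if there are only roots. Otherwise $n\ge6$, since admissible sets and their complements have at least three elements. It suffices to show that any two walls, together with $(1,\dots,1)$, form a matrix with a $3\times3$ minor equal to $\pm1$. For two subsets, take indices from three of the regions into which they cut $\{1,\dots,n\}$. For $u_a-u_b$ and $\alpha_A$, take $a$, and an index other than $a,b$ from each of $A$ and $A^c$. For two roots, take an index occurring only in the first, one occurring only in the second, and one occurring in neither.
\end{proof}

Let $\theta\in\fa$ lie on no wall. Consider triples $(e,\nu,\mathcal F)$, where $(e,\nu)$ is as in \eqref{model} and $\mathcal F$ is a $\nu$-invariant complete flag in each $F_j$. We label the steps of the $j$th flag by the $j$th block, in order of decreasing $\theta_a$. A {\bf subobject} is an $e$-invariant graded subspace $V'\subset V$ such that each $\bigoplus_iV'_i\otimes U_{ij}$ is $\nu$-invariant. Its label set $A$ consists of the steps at which the induced flags jump. A triple is {\bf stable} if $\alpha_A(\theta)<0$ for all proper nonzero subobjects.

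Let $\mathcal Y_\theta$ be the quotient of the stable triples by $G$. It is a GIT quotient of $\{(z,\mathfrak b)\mid\mu(z)\in\mathfrak b\}$ by $H$, where $\mathfrak b$ is a Borel subalgebra, so its construction is local over $Z\git H$. The eigenvalues of $\nu$ give a map $\xi\colon\mathcal Y_\theta\to\fa_\C$, and the equation in \eqref{model} shows that $\alpha_A(\xi)=0$ for every subobject. Put $Y_\theta=\xi^{-1}(0)$. For $u\in\fa$ let
\[x^\theta_u=-\sum u_a\,c_1(\text{step }a).\]
We drop $\theta$ from the notation when it plays no role.

\begin{lemma}\label{facts}
The map $\xi$ is smooth. The map $\mathcal Y_\theta\to Z\git H\times\fa_\C$ is projective, and it is semismall on each fiber of $\xi$. The ring $H^\bullet(Y_\theta)$ is generated by the $x_u$ and the Chern classes of the $V_i$ (twisted by the inverse of one step). If the marking is full, it is generated by the $x_u$.
\end{lemma}

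\begin{proof}
The cotangent bundle of the flag variety of $F_j$ is a Hamiltonian reduction of the space $E_j$ of representations of the doubled chain $\C^1\rightleftarrows\C^2\rightleftarrows\dots\rightleftarrows F_j$. Hence $\mathcal Y_\theta$ is a family of reductions of $Z\times\prod E_j$ by a free action. If $Z$ is ordinary, these are smooth Nakajima quiver varieties for a quiver $\tilde Q$ with one leg for each $F_j$. This quiver has a vertex of dimension one, which serves as a framing. In general, the slice theorem identifies the reductions with quiver varieties near the central fiber. Their tautological bundles are the $V_i$ and, in $K$-theory, differences between members of the flags and sums of the $V_i$. The first two statements now follow from the same facts for quiver varieties \cite{Na,Ka}. The others follow from the theorem of McGerty and Nevins \cite{MN} that tautological classes generate the cohomology of a smooth quiver variety.
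\end{proof}

Let $\mathcal P$ be the pushforward of $\Q_{\mathcal Y_\theta}$ to $Z\git H\times\fa_\C$. By Lemma \ref{facts}, its restriction over any linear subspace of $\fa_\C$ is a shifted semisimple perverse sheaf, each of whose summands dominates that subspace. Morphisms between such sheaves are thus determined over general $\xi$ in the subspace. We call this the {\bf continuation principle}.

Off the walls every triple is stable and the flags are determined by eigenlines, so $\mathcal Y_\theta$ does not depend on $\theta$ there. Hence $\mathcal P$ is canonically independent of $\theta$, and it is $W$-equivariant. The same holds for its restriction $P$ to $\xi=0$, and for the free $\Lambda$-module
\[\HH=H^\bullet_T(Y_\theta),\qquad\Lambda=H_T^\bullet(pt).\]

\subsection{Crossing a wall}
Let $\theta_0$ be a point of the hyperplane $\ker\alpha$ that lies on no other wall. Let $\theta,\theta'$ be nearby points with $\alpha(\theta)>0>\alpha(\theta')$.

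Suppose that $\alpha=\alpha_A$. A $\theta_0$-polystable triple that is not stable is a sum of two stable triples, with label sets $A$ and $A^c$. Modulo scalars its automorphism group is $\C^*$. This group acts on the normal space to the locus of such sums with weights $1$ and $-1$, each with the same multiplicity $k$, and its moment map is $\alpha(\xi)$. Thus $\mathcal Y_\theta\dashrightarrow\mathcal Y_{\theta'}$ is a standard flop of a $\PP^{k-1}$-bundle lying in the smooth divisor $\alpha(\xi)=0$. Over $\xi=0$ write this bundle as $B\xleftarrow{p}\PP\xrightarrow{\iota}Y_\theta$, and put
\[j=\iota_*p^*,\qquad L_\alpha=(-1)^{k-1}j\,p_*\iota^*,\]
summing over the components of $B$. The normal bundle of $\PP$ restricts to the cotangent bundle on each fiber, so $L_\alpha j=kj$ on each component. Hence $L_\alpha$ is a semisimple endomorphism of $P$. On the $\theta_0$-quotient it is $k$ times the projection onto the summand supported on $B$. By the continuation principle on $\ker\alpha$, neither $j$ nor $L_\alpha$ depends on $\theta_0$, and $L_\alpha=L_{-\alpha}$.

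For an ordinary model the components of $B$ are products $Y'\times Y''$ of the varieties attached to dimension vectors $d'+d''=d$, with the same $U_{ij}$ and with label sets $A$ and $A^c$. Counting weights gives
\begin{equation}\label{k}
k=N_A-(d',d''),
\end{equation}
where $N_A$ is the number of positive roots that join $A$ to $A^c$.

For a root we put $L_\rho=-s_\rho$.

\begin{proposition}\label{wall}
For every wall $\alpha$ we have $x_u^{\theta'}-x_u^\theta=\hbar\,\alpha(u)L_\alpha$ as operators on $\HH$.
\end{proposition}

\begin{proof}
We compute in $H^\bullet_T(\mathcal Y_\theta)=\HH$. The identification with $H_T^\bullet(\mathcal Y_{\theta'})$ is given by the common blowup. If $\alpha=\alpha_A$, the two classes differ on the blowup by $\alpha(u)[\mathrm{Exc}]$, where the exceptional divisor $\mathrm{Exc}$ is the fiber product of the two projective bundles. As a correspondence inside the divisor $\alpha(\xi)=0$, it acts by $j'p_*\iota^*$, where $j'$ is the analogue of $j$ for $\theta'$. A standard flop identifies $j'$ with $(-1)^{k-1}j$, so this operator is $L_\alpha$. Pushing forward from the divisor multiplies it by $\hbar$.

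If $\alpha=\rho$, both spaces map to the space of $\theta_0$-stable triples in which one member of the flag is forgotten. These maps are smooth pullbacks of the two Grothendieck resolutions for $\mathfrak{gl}_2$. We again have a standard flop, with $k=2$, and $[\mathrm{Exc}]$ acts by $\hbar(1-s_\rho)$. This time each of the two eigenlines is a subbundle on one side and a quotient on the other. The map between them vanishes on the strict transform of the divisor $\rho(\xi)=0$. So the difference of the classes is $\rho(u)([\mathrm{Exc}]-\hbar)$, which acts by $-\hbar\rho(u)s_\rho$.
\end{proof}

\section{Commuting operators}\label{s2}
In this section we deform the classes $x_u$ to commuting operators with poles along the walls. We then study how they depend on the marking and how they behave near a pole.

\subsection{The operators \boldmath$D_u$}
Let $\Q[\chi]$ be the ring of polynomial functions of $\chi\in\fa$, and let $\K$ be its field of fractions. For a $\Q[\chi]$-algebra $R$ and a graded vector space $M$, put $M_R=\prod_i M^i\otimes R$. The word ``degree'' refers to the grading of $M$. Put
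\[c(z)=\tfrac\hbar2\coth\tfrac{\hbar z}{2}=\tfrac1z+\tfrac{\hbar^2z}{12}+\cdots,\qquad L'_{\alpha_A}=L_{\alpha_A},\qquad L'_\rho=-1-s_\rho.\]
For $u\in\fa$ we define an operator on $\HH_\K$ by
\begin{equation}\label{D}
D_u=x_u^\theta+\sum_{\alpha(\theta)>0}\alpha(u)\Big(\tfrac\hbar2L_\alpha+c(\alpha(\chi))L'_\alpha\Big).
\end{equation}
By Proposition \ref{wall} it is independent of $\theta$. The family is therefore equivariant when $W$ acts simultaneously on $\HH$, $u$, and $\chi$. Setting the equivariant parameters to zero gives operators on $H^\bullet(Y)_\K$, namely
\begin{equation}\label{D0}
D_u=x_u+D_u^0,\qquad D^0_u=\sum_\alpha\frac{\alpha(u)}{\alpha(\chi)}L'_\alpha.
\end{equation}

\begin{proposition}
The operators $D_u$ commute.
\end{proposition}

\begin{proof}
Put $\bar x_u=x_u^\theta+\frac\hbar2\sum_{\alpha(\theta)>0}\alpha(u)L_\alpha$, and fix a sign for each wall. Consider the operators $\bar x_u+\frac\hbar2\sum t_\alpha\alpha(u)L_\alpha$, where the $t_\alpha$ are scalars. The commutator of two of them is a linear expression in $1$, the $t_\alpha$, and the $t_\alpha t_\beta$ with $\alpha\neq\beta$. It vanishes when $t$ is the sign vector of a chamber, since the operators are then cup products on a single $Y_\theta$.

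By \cite{VG}, the linear relations among these monomials on sign vectors are spanned by one relation for each dependent triple of walls. By Lemma \ref{triples} such a triple has $\alpha+\beta+\gamma=0$ after a change of signs, and the relation is $t_\alpha t_\beta+t_\beta t_\gamma+t_\gamma t_\alpha=-1$. The addition formula shows that $t_\alpha=\coth(\hbar\alpha(\chi)/2)$ satisfies it. So the commutator also vanishes at this value of $t$, where the operators differ from the $D_u$ by scalars.
\end{proof}

\begin{example}\label{dunkl}
If $d=(1)$, then the reduced $X$ is a point and $Y$ is the cotangent bundle of the flag variety. The only walls are roots, and \eqref{D0} gives classical Dunkl operators on the coinvariant algebra of $W$. The same formula defines commuting operators on $(\Sym\fa)_\K$.
\end{example}

\subsection{Enlarging the marking}
Suppose that we append a representation to the marking. We mark the new objects with a tilde, regard $\fa$ as a subspace of $\tilde\fa$, and write $\tilde W=W\times W'$.

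\begin{lemma}\label{remove}
Up to a shift, $P$ is the part of $\tilde P$ on which $W'$ acts by the sign character. On the corresponding part of $\tilde\HH$ we have $L_\alpha=\sum L_{\tilde\alpha}$, summed over the walls $\tilde\alpha$ that restrict to $\alpha$. On this part $\tilde D_u=D_u$ for $u,\chi\in\fa$.
\end{lemma}

\begin{proof}
The roots of $W'$ vanish on $\fa$, and every other wall restricts to a wall. Let $\tilde\theta$ be a small perturbation of $\theta$ in a fixed direction, and let $\nu'$ be the new component of $\nu$. Consider the space of stable triples with $\xi=0$, with no flag in the new space, and with $\nu'$ arbitrary. It maps smoothly to $[\mathfrak{sl}/GL]$, because $\nu'$ is the moment map of a free action of $PGL$ on its frame bundle. The space $\tilde Y_{\tilde\theta}$ is the pullback of the Springer resolution. The sign part of the Springer sheaf is the skyscraper at the origin, and the locus $\nu'=0$ is $Y_\theta$. This gives the first statement.

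The inclusion of $P$ is given by pulling back to the bundle of flags over $Y_\theta$ and pushing forward, so it intertwines $x_u^\theta$ and $x_u^{\tilde\theta}$. It is independent of $\theta$ by the continuation principle on $\fa$. The formula for $L_\alpha$ follows by applying Proposition \ref{wall} to both markings and canceling $\hbar$. The formula for $D_u$ then follows from \eqref{D}.
\end{proof}

\subsection{Behavior along a divisor}\label{divisor}
Let $z\in\Q[\chi]$ be irreducible, chosen equal to $\alpha(\chi)$ if it defines a wall $\alpha$. Let $R$ be the completed local ring at $(z)$. Let $M$ be $\HH$, or any graded space with a commuting, $W$-equivariant family of operators of the form \eqref{D0}.

If $z$ is not a wall, put $M^\circ=M_R$. If $z=\alpha(\chi)$, then $zD_u\equiv\alpha(u)L'_\alpha$ modulo $z$. Since $L'_\alpha$ is semisimple, Hensel's lemma splits $M_R$ into two summands, preserved by all $zD_u$, which reduce to the kernel and the image of $L'_\alpha$. Let $M^\circ$ be the first. Each $zD_u$ vanishes on $M^\circ/z$, so $D_u$ preserves $M^\circ$. Its reduction is obtained by omitting the term $c(z)L'_\alpha$ and projecting to $\ker L'_\alpha$.

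When $\alpha=\rho$ is a root, $M^\circ/z$ is the $(-1)$-eigenspace of $s_\rho$. Equivariance under $s_\rho$ then shows that $D_\rho$ reduces to zero, so $D_\rho/z$ also preserves $M^\circ$. Let $\fd$ be the $R$-span of the $D_u$, together with $D_\rho/z$ in the root case. If $M$ is $\HH$, $H^\bullet(Y)$, or $\Sym\fa$, let $1^\circ$ be the projection of $1$ to $M^\circ$, and put
\[v=1^\circ/\Delta(\chi).\]
This lies in $M^\circ$ because $W$ fixes $1$.

\begin{lemma}\label{root}
Let $z=\rho(\chi)$, and let $M$ be $H^\bullet(Y)$ or $\Sym\fa$. Modulo $z$, the vector $v$ is a nonzero multiple of $x_\rho$. The reductions of $D_u$ (for $\rho(u)=0$) and $D_\rho/z$ have highest-degree parts $x_u$ and $x_\rho^2/4$.
\end{lemma}

\begin{proof}
Write $s=s_\rho$ and $D_\rho=y-2(1+s)/z$. Then $y$ is regular at $z=0$, it differs from $x_\rho$ by an operator of degree zero, and $sy(\chi)s=-y(s\chi)$. Hence $sy+ys$ has degree zero and is divisible by $z$. So
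\begin{equation}\label{square}
(y-2s/z)^2-4/z^2=y^2-2(sy+ys)/z
\end{equation}
is regular, with highest-degree part $x_\rho^2$. The left side is $D_\rho^2+4D_\rho/z$, and $D_\rho^2$ reduces to zero on $M^\circ$. This gives the statement about the operators. Next, $zD_\rho1=-4+zx_\rho+zr$ for some $r\in R$. Projecting this equation to $M^\circ$ shows that $1^\circ/z\equiv x_\rho/4$.
\end{proof}

\begin{proposition}\label{faithful}
For any model, if a polynomial in the $D_u$ with coefficients in $\K$ kills $1\in H^\bullet(Y)_\K$, then it acts by zero on $H^\bullet(Y)_\K$.
\end{proposition}

\begin{proof}
It suffices to embed the $D_u$ in a commutative algebra for which $1$ is cyclic. Enlarge the marking by all the $V_i$. For a new index $a$, take $u$ to be the $a$th basis vector minus the first, and let $h_a$ be $\tilde D_u$ with every $L'_\rho$ replaced by $L_\rho$. For each new block consider the generating function of the Calogero--Moser Hamiltonians,
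\[J(t)=\sum\ \prod_{\{a,b\}\text{ matched}}(\chi_a-\chi_b)^{-2}\prod_{a\text{ unmatched}}(t+h_a),\]
where the sum is over partial matchings of the block.

We claim that $J(t)$ has no pole along $z=\chi_a-\chi_b$. The operators $h_a+h_b$, $zh_a$, and $h_l$ for $l\ne a,b$ are regular there. So is $h_ah_b+z^{-2}$, by \eqref{square} applied to $h_a-h_b$. This handles the terms in which $a$ and $b$ are both unmatched or are matched to each other. The terms in which exactly one of them is unmatched occur in pairs, whose coefficients agree at $z=0$, and each pair has a regular sum. The remaining terms are regular.

We may therefore restrict $J(t)$ to general $\chi\in\fa$. There it commutes with the new Weyl groups, so by Lemma \ref{remove} it acts on $H^\bullet(Y)_\K$, commuting with the $D_u$. The highest-degree parts of its coefficients are, up to sign, the Chern classes of $V_i$. By Lemma \ref{facts} and induction on degree, $1$ is cyclic for these coefficients together with the $D_u$.
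\end{proof}

\section{Splitting off the IC sheaf}\label{s3}
Let $Z$ be an ordinary model. By a {\bf multiplicity space} we mean $\Hom(\mathcal K,P)$ for a simple summand $\mathcal K$ of $P$. By semismallness, it occurs in the top cohomology of the fiber over a general point of the support of $\mathcal K$. The $D_u$ act there through their degree zero parts $D_u^0$.

If $d$ is good, the local model at a general point of $X$ is Example \ref{dunkl}. Hence $\IC_X[-2N]$ occurs exactly once in $P$, and it is killed by every $L'_\alpha$. Our goal is to show that the $D_u$ separate it from all other summands, along every divisor in $\fa$.

\subsection{Summands supported on \boldmath$X$}
For these summands we use the operator $C=\sum_\alpha L'_\alpha$, which is $D_u^0$ at $u=\chi$.

\begin{lemma}\label{casimir}
On the cohomology of a component $Y'\times Y''$ of $B$ we have
\[C\circ j=j\circ\big(C\otimes1+1\otimes C-(d',d'')\big).\]
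\end{lemma}

\begin{proof}
If $\alpha(u)=0$, the restriction of $x_u^\theta$ to $\PP$ is pulled back from the corresponding class on $Y'\times Y''$, so $j$ intertwines the two classes. Move $\theta_0$ across a hyperplane of $\ker\alpha$ cut out by another wall. By Lemma \ref{triples}, all the walls $\beta\ne\alpha$ containing this hyperplane restrict to the same form $\bar\beta$, when they are signed to be positive at $\theta_0$. Applying Proposition \ref{wall} to $Y$ and to $Y'\times Y''$ gives $\sum_\beta L_\beta\, j=jL_{\bar\beta}$. Here $L_{\bar\beta}=0$ if $\bar\beta$ is not a wall of either factor.

Every wall of $Y'$ or $Y''$ arises in this way. Summing over the hyperplanes and adding $L_\alpha j=kj$, we see that $j$ intertwines $\sum L_\beta$ with $k+\sum L_{\bar\beta}$. Now use \eqref{k}, together with $C=\sum L_\beta-N$ and $N=N'+N''+N_A$.
\end{proof}

\begin{lemma}\label{primitive}
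Suppose that $Z$ is reduced and the marking is full. Let $M$ be the homology of the central fiber of $Y$ in degree $\dim_\C Y$, and put $\bar M=M/\sum_AL_{\alpha_A}M$. Then $W$ acts on $\bar M$ by the sign character. If $d$ is good and $d\ne(1)$, then $\bar M=0$.
\end{lemma}

\begin{proof}
Let $\mathfrak N$ be the variety of all triples in which $(e,\nu)$ is a nilpotent quiver representation. Fix a Weyl chamber. For $\theta$ in it, the central fiber is the quotient of the stable part of $\mathfrak N$. Restriction thus gives a surjection $r$ from the Borel--Moore homology of $\mathfrak N$, in the appropriate degree, to $\bar M$.

Crossing a wall $\alpha_A$ changes the restriction of a cycle only by components lying in $\PP$, and their classes lie in $L_{\alpha_A}M$. So $r$ is independent of $\theta$ in the Weyl chamber, and it kills every component that is unstable for some such $\theta$. The source of $r$ carries the Springer action of $W$. A simple reflection acts through the partial resolution in which one member of the flag is forgotten \cite{BM}. Taking $\theta$ next to its wall shows that $r$ commutes with it. Hence $r$ is $W$-equivariant.

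Every point of $\mathfrak N$ has a subobject consisting of a line in some $V_i$ that is killed by $e$ and by all components of $\nu$. Suppose that there is a second vertex $i'$. Choose $\theta$ close to a vector that is a positive constant on a block belonging to a multiple of $V_i$, a negative constant on one belonging to a multiple of $V_{i'}$, and zero elsewhere. The line is then destabilizing. Thus every component is killed, and $\bar M=0$.

Now suppose that there is one vertex. Stratify $\mathfrak N$ by the conjugacy class of $\nu$. Modulo smaller strata, the components of a stratum that lie over a given component of the space of pairs $(e,\nu)$ span an irreducible Springer representation. Suppose that $\nu$ has a nonzero component $\nu_j\in\mathfrak{gl}(F_j)$. On one of these components the $j$th flag contains $\ker\nu_j$, since the flags refining $\ker\nu_j\subset\ker\nu_j^2\subset\cdots$ form a component of the Springer fiber. There the line is destabilizing for $\theta$ close to the fundamental weight belonging to $\ker\nu_j$. So $r$ kills the whole representation, modulo smaller strata. It follows that $\bar M$ is spanned by components with $\nu=0$. These have the flag variety as a factor, and $W$ acts on them by the sign character.

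It remains to exclude these components when $d\ge2$ is good. The quiver then has $g\ge2$ loops. We count dimensions as in \cite[\S6]{CB3}. For the trivial simple module $S$ and any module $V'$,
\[\dim\Ext^1(V',S)-\dim\Hom(V',S)=\dim\Hom(S,V')+(2g-2)\dim V'.\]
By induction, the stack of nilpotent modules with socle layers of dimensions $l_1,l_2,\dots$ has dimension at most
\[(g-1)d^2-g\sum l_s^2+\sum l_sl_{s+1}\ \le\ (g-1)d^2-(2g-1).\]
A component with $\nu=0$ therefore has dimension at most $N+(g-1)(d^2-2)$ in $Y$. This is less than $\frac12\dim Y=N+(g-1)(d^2-1)$.
\end{proof}

\begin{proposition}\label{onX}
If $d$ is good, then $C$ is invertible on the multiplicity space of every summand supported on $X$ other than $\IC_X[-2N]$.
\end{proposition}

\begin{proof}
We first show, for arbitrary $d$, that every eigenvalue of $C$ on a summand supported on $X$ equals $-\sum_{a<b}(\gamma_a,\gamma_b)$ for some decomposition $d=\sum\gamma_a$ into nonzero dimension vectors. We use induction on $\sum d_i$.

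Pass to the local model at a general point of the support, and enlarge its marking. By Lemmas \ref{slice} and \ref{remove}, it is enough to treat the space $M$ of Lemma \ref{primitive}. On $\bar M$ we have $C=0$, which corresponds to the trivial decomposition. The space $L_{\alpha_A}M$ lies in the image under $j$ of the cohomology of those summands for $Y'\times Y''$ that are supported on $X'\times X''$. On this image the claim follows from Lemma \ref{casimir} and the inductive hypothesis.

If $d$ is good and the summand is not $\IC_X[-2N]$, then $\bar M=0$, so the decomposition has at least two terms. The eigenvalue is then $-\frac12\sum(\gamma_a,d-\gamma_a)>0$.
\end{proof}

\begin{remark}
Lemma \ref{casimir} is a geometric form of the Casimir identity for a Kac--Moody algebra. Lemma \ref{primitive} is parallel to the theorem of \cite{DHS} that IC sheaves generate the BPS Lie algebra.
\end{remark}

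\subsection{The remaining summands}
On these summands $C$ may have a kernel, so we need a second operator. From now on $d$ is good. Write $\Delta(x)=\prod_{\rho>0}x_\rho$.

\begin{proposition}\label{offX}
There is a polynomial $\delta$ in the $D_u$, with coefficients in $\K$, with the following properties.
\begin{itemize}
\item[(a)] It acts by zero on the multiplicity space of every summand not supported on $X$.
\item[(b)] Its constant term is a nonzero rational number.
\item[(c)] For every $z$, it has coefficients in $R$ when it is written in a basis of $\fd$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f$ be a product of classes $x_\rho$ for distinct positive roots. On the bundle $\PP$ of a wall $\alpha_A$ it has degree at most $N_A$ in the hyperplane class. Since $d$ is good, \eqref{k} gives $N_A<k-1$, so $L_{\alpha_A}f=0$. Hence
\[x_\rho f=D_\rho f+\sum_{\rho'>0}\frac{\rho'(\rho)}{\rho'(\chi)}(f+s_{\rho'}f),\]
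both in $H^\bullet(Y)_\K$ and in $(\Sym\fa)_\K$. Up to sign, $s_{\rho'}f$ is again such a product, of the same length. By induction on the length we obtain a polynomial $\delta$, with poles only along roots, such that
\begin{equation}\label{delta}
\delta(D)\cdot1=\Delta(\chi)\Delta(x)
\end{equation}
in both spaces.

Up to sign, $\Delta(x)$ is the Euler class of the bundle of nilradicals of the flags. This bundle has the section $\nu$, which vanishes only over $X$. So \eqref{delta} vanishes on the fiber over any point outside $X$. By Lemma \ref{slice} that fiber is the central fiber of a model, and (a) follows from Proposition \ref{faithful}.

For (b), pass to the coinvariant algebra. There the kernel of $C$ is the line spanned by $\Delta(x)$, which is killed by all $D_u$. The spectral projection of $D_\chi=x_\chi+C$ onto this line is polynomial in $\chi$, is $W$-equivariant, and commutes with the $D_u$. By homogeneity and equivariance it takes $1$ to $b\,\Delta(\chi)\Delta(x)$ for some $b\in\Q$. Applying it to \eqref{delta} gives $b\,\delta(0)=1$.

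In (c) we may assume that $z$ is a root. Let $l\ge0$ be minimal such that $z^l\delta$ has coefficients in $R$. By \eqref{delta}, $\delta(D)v$ lies in $(\Sym\fa)^\circ$. If $l>0$, the reduction of $z^l\delta$ is therefore a nonzero polynomial that kills $v$ modulo $z$. This contradicts Lemma \ref{root}, since the highest-degree parts listed there are algebraically independent as $u$ runs over a basis of $\ker\rho$.
\end{proof}

\subsection{The idempotent}\label{idempotent}
Let $M$ be any multiplicity space other than that of $\IC_X[-2N]$. Propositions \ref{onX} and \ref{offX} show that, for every $z$, the commuting operators in $\fd$ have no common kernel on $M^\circ/z$. In particular, for general $w\in\fa$, the operator $D^0_w$ is invertible on $M_\K$.

Write $\IH=\IH_T^\bullet(X)$, viewed as a shifted summand of $\HH$. The operator $D_w^0$ is zero on $\IH_\K$ and invertible on its complement. Solving degree by degree gives a unique idempotent $\eps$ on $\HH_\K$ that commutes with $D_w$ and equals the projection to $\IH$ plus terms that raise the degree. It is a spectral projection of $D_w$, so it commutes with every $D_u$. The projection identifies $\eps\HH_\K$ with $\IH_\K$, and we write $\bar D_u$ for the resulting operators on $\IH_\K$.

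\begin{proposition}\label{poly}
The homogeneous components of $\eps$ and of $\bar D_u$ are polynomial in $\chi$. If the marking is enlarged, the new operators $\bar D_u$ restrict to the old ones for $u,\chi\in\fa$.
\end{proposition}

\begin{proof}
Given $z$, choose an element of $\fd$ that is invertible on all the spaces $M^\circ$ above. Hensel's lemma applied to this element splits off a summand of $\HH^\circ$ lifting $\IH_R$. By uniqueness the resulting idempotent is $\eps$. So $\eps$ and the $\bar D_u$ are defined over $R$, and $\eps\HH_R\subset\HH^\circ$. A rational function with no pole along any divisor is a polynomial.

For $\chi\in\fa$, the new idempotent commutes with $W'$. Its image lies in the sign part, because the image of its leading term does. By Lemma \ref{remove} and uniqueness, it restricts to the old idempotent.
\end{proof}

\section{The ring structure on a stalk}\label{s4}
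We continue with a good ordinary model. We first assume that the marking is full, and show that the $D_u$ define a product with no poles. Then we remove this assumption.

\subsection{A cyclic vector}
If the marking is full, Lemma \ref{facts} and induction on degree show that $1$ generates $\HH$ under the $D_u$, over any ring containing $\Lambda$ and all $c(\alpha(\chi))$. Over such a ring, $\HH$ has a unique commutative ring structure $\star$ with unit $1$ for which the $D_u$ are multiplication operators.

\begin{lemma}\label{cyclic}
Suppose that the marking is full. For every $z$, the vector $v$ generates $\HH^\circ$ under $\fd$ after localization at the prime $(z)$ of $\Lambda_R$.
\end{lemma}

\begin{proof}
We have just seen this when $z$ is not a wall. If $z=\rho(\chi)$, the $(-1)$-eigenspace of $s_\rho$ on $H^\bullet(Y)$ is generated from $x_\rho$ by $x_\rho^2$ and the $x_u$ with $\rho(u)=0$. The claim then follows from Lemma \ref{root} and Nakayama's lemma.

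Now let $z=\alpha(\chi)$ with $\alpha=\alpha_A$. Since $k\ge2$ we have $L_\alpha1=0$. We must show that $1$ generates $\ker L_\alpha$ under the reduced operators, for general equivariant parameters and general $\chi\in\ker\alpha$. These operators are meromorphic in the parameters and cyclicity is an open condition, so we may check it in a limit. Take $\theta$ next to $\theta_0\in\ker\alpha$, put $\hbar\chi=-t\theta_0$, and let $t\to\infty$. Then $\frac\hbar2+c(\beta(\chi))\to0$ for every wall $\beta\neq\alpha$ with $\beta(\theta)>0$. Up to scalars, the operators tend to $x_u=x_u^\theta$ followed by projection to $\ker L_\alpha$.

Extend scalars to an algebraic closure $\mathbb F$ of the fraction field of $\Lambda$, and suppose that $1$ is not cyclic. Then there is a nonzero functional $\phi$ on $\HH$, and there are scalars $\lambda_u$, such that $\phi$ kills $1$, the image of $L_\alpha$, and $(x_u-\lambda_u)\ker L_\alpha$ for all $u$. If $\alpha(u)=0$ then $x_u$ commutes with $L_\alpha$, so $\phi$ kills $(x_u-\lambda_u)\HH$. Fix $x=x_u$ and $\lambda=\lambda_u$ for one $u$ with $\alpha(u)=1$. Since the $x_u$ generate $\HH$, we may regard $\phi$ as a functional on $\mathbb F[x]$.

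The functional $\psi=\phi\circ(x-\lambda)$ kills $\ker L_\alpha=\ker p_*\iota^*$, so it factors through $H_T^\bullet(B)$. As the marking is full, $B=Y'\times Y''$ for a single pair $d',d''$, and its cohomology is generated by the $x_u$ with $\alpha(u)=0$. Since $\phi(1)=0$, we have
\begin{equation}\label{phi}
\phi(f)=\psi\Big(\frac{f(x)-f(\lambda)}{x-\lambda}\Big),
\end{equation}
so $\psi\ne0$. Hence $\psi$ is a nonzero multiple of $\kappa\circ p_*\iota^*$, where $\kappa\colon H_T^\bullet(B)\to\mathbb F$ is a ring homomorphism with $\kappa(x_u)=\lambda_u$. In particular $\psi(x^l)=0$ for $l<k-1$, while $\psi(x^{k-1})\ne0$. By \eqref{phi}, $\phi$ is nonzero on every polynomial of degree exactly $k$. We will contradict this by finding a relation of degree $k$.

View the triples as modules over the preprojective algebra of $\tilde Q$. Choose a vertex $o$ of dimension one. After replacing $\alpha$ by $-\alpha$ at the outset if necessary, the modules in $Y'$ are nonzero at $o$. We trivialize the tautological lines at $o$. For modules $\mathsf V_1\in Y'$ and $\mathsf V\in Y$ there is a standard complex $C^0\to C^1\to C^2$ of tautological bundles, with cohomology
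\[\Hom(\mathsf V_1,\mathsf V),\qquad\Ext^1(\mathsf V_1,\mathsf V),\qquad\Hom(\mathsf V,\mathsf V_1)^*\otimes\hbar.\]
The first group vanishes, since a nonzero map would be injective and would destabilize $\mathsf V$. A nonzero map $\mathsf V\to\mathsf V_1$ is surjective, hence nonzero at $o$. So if we adjoin to $C^1$ a copy of the summand of $C^2$ at $o$, the complex becomes exact at both ends. Its middle cohomology $\mathcal N$ is a vector bundle on $Y'\times Y$ of rank $k+\dim Y'-1$. Thus the localized integral
\[f=\int_{Y'}c_{k+\dim Y'}(\mathcal N)\]
vanishes in $\HH$. The terms of the complex express $f$ as a polynomial in the $x_u$.

Evaluate this polynomial on the family $\mathsf V=\mathsf V'\oplus(\mathsf V''\otimes\ell)$ over $B\times B\C^*$, where $\ell$ is the universal line. Up to a trivial line, the class of $\mathcal N$ becomes a sum of two bundles. One is $\Ext^1(\mathsf V_1,\mathsf V'')\otimes\ell$, of rank $k$. The other is Nakajima's bundle on $Y'\times Y'$, whose top Chern class is the class of the diagonal \cite[\S3]{MN}. So $f$ becomes the Euler class of $\Ext^1(\mathsf V',\mathsf V'')\otimes\ell$. On this family $x$ equals $\pm c_1(\ell)$ plus a class from $B$. Applying $\kappa$, we see that $f$ has degree exactly $k$ in $\mathbb F[x]$. But $\phi(f)=0$, which is the desired contradiction.
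\end{proof}

\subsection{The product}

\begin{theorem}\label{stalk}
For every good ordinary model, $\IH_{\Q[\chi]}$ has a commutative algebra structure over $\Lambda_{\Q[\chi]}$, with unit $1\in\IH^0_T(X)$, for which the $\bar D_u$ are multiplication operators. It is homogeneous if $\chi$ is given degree $-2$. These structures can be chosen compatibly with enlargement of the marking, change of torus, and isomorphisms of models.
\end{theorem}

\begin{proof}
Suppose first that the marking is full, and fix $z$. The product $a\circ b=\Delta(\chi)\,a\star b$ is defined on $\HH^\circ[1/z]$ and has unit $v$. By Lemma \ref{cyclic} it has no pole at the prime $(z)$. As $\HH^\circ$ is free over the regular ring $\Lambda_R$, the product is defined on $\HH^\circ$, and hence on its factor $\eps\HH_R$. This holds for every $z$. So $\circ$ induces a ring structure on $\IH_{\Q[\chi]}$, with unit $\eps(1)/\Delta(\chi)$.

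This structure is homogeneous, since the factor $\Delta(\chi)$ cancels the shift by $2N$. Its unit is therefore a nonzero rational multiple of $1\in\IH_T^0(X)$ plus terms of higher degree. Thus $1$ is invertible, and $ab=a\circ b\circ1^{-1}$ is a product with unit $1$. It is the only one with the stated properties, because $1$ generates $\IH_\K$ under the $\bar D_u$. By this uniqueness and Proposition \ref{poly}, it has all three compatibilities among full markings.

An arbitrary marking has a full, $T$-equivariant enlargement: append the isotypic components of $\bigoplus F_j$. We define the product by restricting the product of such an enlargement to $\chi\in\fa$. Any two enlargements lie in a third, so the result does not depend on the choice. The $\bar D_u$ are multiplication operators by Proposition \ref{poly}.
\end{proof}

\section{Gluing in the derived category}\label{s5}
It remains to show that the products of Theorem \ref{stalk} come from a morphism of sheaves. We first enlarge $X$ so that its strata have no odd cohomology. We then construct the morphism one stratum at a time, following the method of \cite{BP}.

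\subsection{Charts}\label{charts}
Fix $H$. A {\bf type} $\sigma$ is an isomorphism class of reduced good ordinary models $Z_\sigma$ with group $H$. By Lemma \ref{slice} every point of $X_\sigma$ has a type $\tau$, and $\dim X_\tau<\dim X_\sigma$ except at the cone point. Let $\Sigma$ be a finite set of types that contains, along with each $\sigma$, the types of all points of $X_\sigma$.

\begin{definition}
A {\bf chart} is a complex $H$-manifold $Z$ with an analytic Hilbert quotient, together with a line bundle $\mathcal L$ on $Z\git H$ and an equivariant map $\mu\colon Z\to\fh\otimes\mathcal L$. Locally over $Z\git H$ it is required to be isomorphic to $Z_\sigma\times\C^l$ for some $\sigma\in\Sigma$ and some $l$. A {\bf morphism} of charts is a composite of structure-preserving maps that have the form $(z,a)\mapsto(z,g(z,a))$ in suitable local coordinates.
\end{definition}

Each chart gives a space $X=\mu^{-1}(0)\git H$, stratified by type. Let $\DD(\Sigma)$ be the homotopy limit, over all charts, of the constructible derived categories of these spaces. Morphisms of charts are transverse to the strata. Hence tensor products, and the six functors attached to open and closed unions of strata, are computed chart by chart. In particular, Deligne's construction gives an object $\IC\in\DD(\Sigma)$, and a ring structure on it induces one on every $\IC_X$.

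Let $K_\sigma$ be the group of automorphisms of $Z_\sigma$ that commute with $H\times\C^*$ and rescale $\mu$. Such an automorphism preserves the orbit $H/G$ and is linear on $E$, and its effect on $\nu$ is then forced. So $K_\sigma$ is the quotient by $G$ of the normalizer of $G$ in $H\times GSp(E)$, where $GSp(0)=\C^*$. It is reductive. We let $T_\sigma$ be a maximal torus.

\begin{lemma}\label{stratum}
Let $\sigma\in\Sigma$ have maximal dimension. The objects of $\DD(\Sigma)$ supported on the stratum of type $\sigma$ form a category equivalent to $D^b_{K_\sigma}(pt)$.
\end{lemma}

\begin{proof}
Let $Z$ be a chart, and let $S\subset X$ be its stratum of type $\sigma$, which is closed. Filter the functions on $Z$ multiplicatively, placing the ideal of the union of the closed orbits over $S$ in degree one and the components of $\mu$ in degree two. On $Z_\sigma\times\C^l$ this is the filtration by $\C^*$-weights. The associated deformation to the normal cone, with parameter $t$ and with $\mu$ replaced by $\mu/t^2$, is again a chart. Indeed, near $t=0$ it has coordinates $(z,a,t)$, where $(t\cdot z,a)$ are coordinates on $Z$.

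The stratum of type $\sigma$ in this chart is $S\times\C$. The fiber at $t=1$ is $Z$, and the fiber at $t=0$ is the bundle with fiber $Z_\sigma$ associated to a $K_\sigma$-torsor on $S$. The construction is functorial in $Z$, and the inclusions of the two fibers are morphisms of charts that induce homotopy equivalences on the strata of type $\sigma$. So the limit of the categories of locally constant complexes on $S$ is unchanged if we take it only over $K_\sigma$-torsors on complex manifolds. That limit is $D^b_{K_\sigma}(pt)$.
\end{proof}

Thus an object of $\DD(\Sigma)$ has a $T_\sigma$-equivariant stalk at each type. The stalk of $\IC$ is $\IH_\sigma=\IH^\bullet_{T_\sigma}(X_\sigma)$. It is free and even, being a summand of $\HH$. By duality the costalk $\IH_\sigma^!$ is also free and even, and it embeds in $\IH_\sigma$ by the localization theorem.

\begin{lemma}\label{hom}
For $l\ge0$ and $\sigma$ of maximal dimension, there is an exact sequence
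\[0\to\Hom^\bullet_\Lambda(\IH_\sigma^{\otimes l},\IH_\sigma^!)^{N(T_\sigma)}\to\Hom^\bullet_{\DD(\Sigma)}(\IC^{\otimes l},\IC)\to\Hom^\bullet_{\DD(\Sigma\smallsetminus\sigma)}(\IC^{\otimes l},\IC)\to0,\]
where $N(T_\sigma)$ is the normalizer in $K_\sigma$. A morphism $\IC^{\otimes l}\to\IC$ of any degree is determined by its maps on stalks.
\end{lemma}

\begin{proof}
Let $i$ be the inclusion of the closed stratum. By Lemma \ref{stratum} the first term is $\Hom^\bullet(i^*\IC^{\otimes l},i^!\IC)$, so the three terms belong to a long exact sequence. The first is even. By induction so is the third, and hence so is the second. The last statement follows by the same induction, using $\IH^!_\sigma\subset\IH_\sigma$.
\end{proof}

\subsection{The multiplication map}

\begin{lemma}\label{global}
There are elements of $\End^\bullet_{\DD(\Sigma)}(\IC)_\K$ that induce the operators $\bar D_u$ on all stalks.
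\end{lemma}

\begin{proof}
Take $\theta$ off the walls of all types in $\Sigma$. The constructions of $Y_\theta$, $P$, and $L_\alpha$ are local over $Z\git H$ and commute with morphisms of charts. On each chart $P$ is perverse up to shift, so it has no negative self-extensions. The compatible degree zero endomorphisms $L_\alpha$, and the projection onto $\IC[-2N]$, therefore define endomorphisms in the homotopy limit. So do the Chern classes $x_u^\theta$ and $\hbar=c_1(\mathcal L)$. Hence \eqref{D} defines elements of $\End^\bullet(P)_\K$.

Since $\Sigma$ is finite, we can choose $w$ so that $D_w^0$ is invertible on the complement of $\IC[-2N]$. The construction of $\eps$ and $\bar D_u$ in Section \ref{idempotent} now applies in $\End^\bullet(P)_\K$. By the uniqueness of $\eps$ it commutes with passage to stalks.
\end{proof}

\begin{theorem}\label{glue}
There is a unique $m\in\Hom^\bullet_{\DD(\Sigma)}(\IC\otimes\IC,\IC)_{\Q[\chi]}$ that induces the product of Theorem \ref{stalk} on every stalk. Its value at $\chi=0$ is a ring structure on $\IC$.
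\end{theorem}

\begin{proof}
Uniqueness and the last statement follow from Lemma \ref{hom}. For existence we use induction on the largest dimension of a type, for all $H$ simultaneously, and then on the size of $\Sigma$. Let $\sigma$ have maximal dimension. By Lemma \ref{hom}, the morphism on $\Sigma\smallsetminus\sigma$ extends to some $m_1$ on $\Sigma$. We claim that
\begin{equation}\label{claim}
m_1(a,b)-ab\in(\IH^!_\sigma)_{\Q[\chi]}\qquad\text{for all }a,b\in\IH_\sigma.
\end{equation}
Both products are $N(T_\sigma)$-invariant. So, granting the claim, Lemma \ref{hom} lets us correct $m_1$ at $\sigma$ without changing it elsewhere. To prove the claim we may assume that $\Sigma$ consists of the types of the points of $X_\sigma$.

Suppose first that the marking of $\sigma$ is full. We may check \eqref{claim} over $\K$, and there we may take $a=f(\bar D)\cdot1$ for a monomial $f$. By Lemma \ref{global}, $f(\bar D)$ is an endomorphism of $\IC$, and $a$ extends to a global section of $\IC$. Consider the endomorphism $m_1(a\otimes-)-f(\bar D)$. It vanishes on the stalk at every $\tau\ne\sigma$, because there $m_1$ is a product with unit $1$ for which the $\bar D_u$ are multiplications. By Lemma \ref{hom} it vanishes on $\Sigma\smallsetminus\sigma$, and so its stalk at $\sigma$ takes values in $\IH^!_\sigma$. Since $f(\bar D)b=ab$, this proves \eqref{claim}.

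In general, choose a full $T_\sigma$-equivariant enlargement $\tilde\sigma$, with group $H\times H'$. Let $\tilde\Sigma$ be the set of types of its points. Taking the zero set of the $\fh'$-component of $\mu$ and dividing by $H'$ turns a chart for $\tilde\Sigma$ into a chart for $\Sigma$ with the same $X$. This gives a pullback functor $\DD(\Sigma)\to\DD(\tilde\Sigma)$. The types in $\tilde\Sigma\smallsetminus\tilde\sigma$ have smaller dimension, so by the previous case there is a morphism $\tilde m$ on $\tilde\Sigma$. Restrict it to $\chi\in\fa$. By Theorem \ref{stalk} and Lemma \ref{hom}, it agrees with the pullback of $m_1$ on $\tilde\Sigma\smallsetminus\tilde\sigma$. Their difference at $\tilde\sigma$ therefore takes values in the costalk. Restricting to $T_\sigma$ gives \eqref{claim}.
\end{proof}

\subsection{Removing the ambient manifold}
A moduli stack of sheaves does not come with a global moment map, so we need a version of Theorem \ref{glue} that uses only the zero set. A {\bf thin chart} is a complex $H$-space with an analytic Hilbert quotient $X$ that is isomorphic, locally over $X$, to
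\[\big(H\times_G\mu_E^{-1}(0)\big)\times\C^l\]
for a type in $\Sigma$. Section \ref{charts} applies to thin charts without change, using the ordinary normal cone. The group $K_\sigma$ is replaced by the group $K_\sigma^0$ of automorphisms of $H\times_G\mu_E^{-1}(0)$ that commute with $H\times\C^*$. Call a type {\bf totally negative} if it comes from a quiver whose form is negative on every pair of vertices, equal or not.

\begin{theorem}\label{thin}
If all types in $\Sigma$ are totally negative, then $\IC_X$ has a ring structure for every thin chart, compatibly with morphisms of thin charts.
\end{theorem}

\begin{proof}
We first show that $K_\sigma=K_\sigma^0$ when $E\ne0$. An element of $K^0_\sigma$ is represented by a pair $(h,\psi)\in H\times GL(E)$ that normalizes $G$ and preserves the ideal of $\mu_E^{-1}(0)$. We must show that $\psi$ rescales the symplectic form $\omega$. Write $\psi^*\omega=\omega(b\,\cdot,\cdot)$, where $b$ commutes with $G$. The moment maps of $\omega$ and $\psi^*\omega$ span the same space of quadrics. So multiplication by $b$ preserves the image of $\fg$ in $\End E$, and hence the image $\mathfrak t$ of a Cartan subalgebra. It follows that $b$ acts on each nonzero weight space of $E$ by a scalar, and that the weight is an eigenvector of the induced map of $\mathfrak t^*$ with that eigenvalue. The nonzero weights of $E$ are all the roots of $\mathfrak{gl}(V)$, so these eigenvalues coincide. As $E^G=0$, the operator $b$ is a scalar.

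Now consider the functor $Z\mapsto\mu^{-1}(0)$ from charts to thin charts. It induces a map between the two versions of the exact sequence of Lemma \ref{hom}. This map is an isomorphism on the first terms when $E\neq0$. When $E=0$ it is an isomorphism on them in degree zero. By induction, the spaces of degree zero morphisms $\IC^{\otimes l}\to\IC$ are the same for charts and for thin charts, for every $l$. So the ring structure of Theorem \ref{glue} descends, together with its axioms.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
In case (a), suppose first that $d$ is good, and take the ordinary model $Z$ for any marking. By Lemma \ref{slice}, a $\Gamma$-invariant neighborhood of $\mu^{-1}(0)$ is a chart, as is its twist by any $\Gamma$-torsor on a complex manifold. Theorem \ref{glue} therefore gives a ring structure in $D^b_\Gamma(X)$.

For arbitrary $d$, Crawley-Boevey \cite[Theorem 1.1]{CB2} shows that taking direct sums identifies $X(Q,d)$ with a product of symmetric powers of varieties $X(Q,d')$ with $d'$ good. Thus $X$ is the quotient of a product of such varieties by a finite group that permutes the factors. The sheaf $\IC_X$ is the invariant part of the pushforward of the exterior product of their IC sheaves, so it inherits a ring structure.

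In cases (b) and (c), let $\mathfrak M\to X$ be the moduli stack with its good moduli space. Davison \cite[\S5]{Da} proves that this map is \'etale locally isomorphic to $[\mu_E^{-1}(0)/G]\to X(Q,d)$. The vertices of $Q$ are the distinct stable summands of the given polystable object, $d$ records their multiplicities, and $(\,,)$ is their Euler form. In case (b) this form takes the value $(2-2g)r_1r_2$ on summands of ranks $r_1$ and $r_2$, where $g$ is the genus. In case (c) it takes the value $-l_1l_2\mathbf v_0^2$ on summands with Mukai vectors $l_1\mathbf v_0$ and $l_2\mathbf v_0$, where $\mathbf v_0$ is primitive. In both cases it is at most $-2$, so every local quiver is good and totally negative.

Let $\mathcal E$ be the vector bundle on $\mathfrak M$ given in case (b) by the fiber at a point of the curve, and in case (c) by the global sections of a sufficiently positive twist. It is additive on direct sums, so $\mathcal E^{\oplus3}$ restricts to a marking at every closed point. Near a closed point, a vector bundle is determined by the representation of the stabilizer on its fiber. Hence the frame bundle of $\mathcal E^{\oplus3}$ is a thin chart with quotient $X$ and with finitely many types. Theorem \ref{thin} completes the proof.\qed

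\begin{remark}
The ring structure does not depend on the marking or on $\mathcal E$. Given two choices, the marking that lists both is an enlargement of each. By Theorem \ref{stalk} the resulting products at $\chi=0$ agree on stalks, so they are equal by Lemma \ref{hom}.
\end{remark}

\end{document}
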